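# STRUCTURE THEOREMS FOR EMBEDDED SURFACES WITH BOUNDED WILLMORE ENERGY

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the singularities of limits of embedded disks in $\mathbb R^3$ whose mean curvature is bounded in $L^2$, with no bound on area or curvature. The singular set is 1-rectifiable and, away from finitely many points, the disks spiral around it like helicoids. This extends the Colding–Minicozzi theory to the scale invariant exponent, below which it fails. As an application, a properly embedded surface of finite topology and finite Willmore energy either has finite total curvature or is helicoidal at infinity.

## Introduction

Colding and Minicozzi [4] proved that an embedded minimal disk in $\mathbb R^3$ is locally either a graph or a double spiral staircase. If the boundaries of a sequence of such disks go to infinity and the curvature blows up, a subsequence converges to a foliation by planes away from a curve, which Meeks [9] showed to be an orthogonal line. Meeks and Tinaglia [15] extended this to constant mean curvature. Tinaglia [19] posed the problem of classifying the singularities when the mean curvature is only bounded in $L^p$, with a view to the global geometry of such surfaces. As a first step he found a multi-valued graph on the scale of the curvature, assuming also bounds on $|A|$ and $\nabla H$.

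In this paper we give the classification for $p=2$, that is, for bounded Willmore energy $\int H^2$. This is the scale invariant exponent, and the results fail for $p<2$. At this exponent even a nearly flat graph satisfies no gradient estimate, so we measure regularity by the scale
$$\rho(y)=\sup\Big\{r:\ \mathcal B_r(y)\Subset \Sigma\setminus\partial\Sigma,\ \int_{\mathcal B_r(y)}|A|^2\le\varepsilon_0\Big\}.$$
Here $\mathcal B_r(y)$ is the intrinsic ball and $\varepsilon_0$ is a small absolute constant. On the scale $\rho$ the surface has a bi-Lipschitz conformal parametrization. The *singular set* of a sequence $\Sigma_n$ consists of the limits of points $y_n\in\Sigma_n$ with $\rho(y_n)\to0$.

Roughly, a surface is *$\delta$-helical* in a ball if, up to a relative error $\delta$, it fills the ball with parallel sheets that spiral about an orthogonal line. The precise definition is in Section 4.

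**Theorem 0.1.** *Let $U\subset\mathbb R^3$ be open and $W\ge1$. Let $\Sigma_n$ be compact connected embedded surfaces with $\partial\Sigma_n\cap U=\emptyset$ and $\int_{\Sigma_n}H^2+b_1(\Sigma_n)\le W$. After passing to a subsequence, the singular set $\mathcal S\subset U$ has the following properties.*

1. *It is closed in $U$, and $\rho$ is uniformly bounded below on compact subsets of $U\setminus\mathcal S$.*
2. *Given a small $\delta>0$, the following holds for all but at most $C(\delta)W$ points $p\in\mathcal S$. There are $y_n\in\Sigma_n$ converging to $p$ such that, for each sufficiently small $r$, $\Sigma_n$ is $\delta$-helical in $B_r(y_n)$ for $n$ large.*
3. *It is countably 1-rectifiable.*

When the energy tends to zero, the limits are the same as for minimal disks.

**Theorem 0.2.** *Let $\Sigma_n$ be compact embedded disks whose boundaries leave every compact set, with $\int_{\Sigma_n}H^2\to0$. A subsequence satisfies one of the following.*

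1. *The singular set is empty and the limit is a closed, possibly empty, union of parallel planes.*
2. *The singular set is empty and the limit is a helicoid, possibly with multiplicity.*
3. *The singular set is a line $\ell$, and away from $\ell$ the disks converge to the foliation by planes orthogonal to $\ell$. They spiral about $\ell$, and every point of $\ell$ is a limit of points about which suitable dilations subconverge to a helicoid.*

Both theorems come from a quantitative statement, Theorem 4.2, which also gives a one-sided curvature estimate (Corollary 4.3). Since the energy is scale invariant, the theory applies at infinity as well.

**Theorem 0.3.** *Let $\Sigma\subset\mathbb R^3$ be a connected properly embedded surface of finite topology, with compact or empty boundary and $\int_\Sigma H^2<\infty$. Exactly one of the following holds.*

1. *$\int_\Sigma|A|^2<\infty$.*
2. *For every $R_n\to\infty$, a subsequence of $\Sigma/R_n$ converges to a foliation of $\mathbb R^3$ by parallel planes, spiraling about the orthogonal line through the origin.*

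In particular, such a surface has finite total curvature if it misses an open cone. We do not claim that the foliation in (2) is independent of the sequence.

For minimal surfaces, sharper forms of Theorem 0.3 are due to Collin [6], Meeks and Rosenberg [14], Bernstein and Breiner [1], and Meeks and Pérez [10]. The regularity of the singular set of minimal disks was studied by Meeks [9] and White [21]. The earlier local estimates that we know for $H\in L^p$ start from a bound on area or total curvature [2, 3, 17, 18], which excludes degenerating helicoids. The recent work of Li and Yin [7] on ends of Willmore surfaces assumes pointwise curvature decay.

The proofs for minimal disks use stable barriers and an equation for the separation between sheets. Neither is available here. We argue instead by induction on scale, as in the chord-arc argument of [5], and we use the minimal theory only on limits. The difficulty at $p=2$ is that the sheets may tilt a little on each of arbitrarily many scales. However, the energy in $B_r(y)$ is at most $r$ for all $y$ outside a set of small one-dimensional content. At such points the total tilt is small, and this is enough to straighten the singular curve.

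## 1. Minimal surfaces

Surfaces are smooth and embedded. We write $H=(k_1+k_2)/2$, so $|A|^2=4H^2-2K$. Euclidean balls are $B_r(x)$, with $B_r=B_r(0)$, and $2B$ is the concentric double of $B$. Homology and intersection numbers are taken mod 2. The letters $C,c$ denote absolute positive constants. The function $\rho$ is 1-Lipschitz for the intrinsic distance.

A leaf of a minimal lamination is a *limit leaf* if other local leaves accumulate on it. We call a leaf *stable* if its two-sided cover is stable. We use the following results.

**Theorem 1.1.**
1. [11] *Limit leaves are stable.*
2. [16] *A stable leaf satisfies $|A|\le C/t$ at intrinsic distance $t$ from its boundary.*
3. [12, Stability Lemma] *A two-sided stable minimal surface that is complete, or complete outside one point of $\mathbb R^3$, is flat.*

**Theorem 1.2** [12]. *A minimal lamination of $B_r\setminus\{0\}$ with $|z||A|(z)$ bounded extends to a minimal lamination of $B_r$.*

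**Theorem 1.3** [13, Theorem 1.4(6) and Section 4]. *Let $X\subset\mathbb R^3$ be closed and countable. If a minimal lamination of $\mathbb R^3\setminus X$ has a non-flat leaf $L$ of finite genus, then $L$ is the only leaf and $\overline L$ is a smooth properly embedded minimal surface.*

**Theorem 1.4** [14]. *A non-flat, simply connected, properly embedded minimal surface in $\mathbb R^3$ is a helicoid.*

On the helicoid $(t\cos\theta,t\sin\theta,a\theta)$ of *pitch* $a>0$, the distance to the axis is $d=|t|$, and
$$\rho\ge ca,\qquad |\rho-d|\le Ca.\tag{1.1}$$
Indeed, $|A|^2=2a^2/(t^2+a^2)^2$, and on the axis $\rho$ is a fixed multiple of $a$. The intrinsic ball of radius $d-Ca$ lies in half a turn of $\{|t|\ge Ca\}$, where $\int|A|^2\le\pi/C^2$.

## 2. Compactness theorems

**1. Charts.** A *chart of radius $r$ at $y$* is a conformal embedding $F$ of the planar disk $D_r$ into $\Sigma$, with $F(0)=y$ and conformal factor $e^\lambda\in[1/2,2]$. Any conformal immersion satisfies
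$$\Delta F=2e^{2\lambda}HN.\tag{2.1}$$

Suppose that $F_n$ are conformal immersions of a disk, with $F_n(0)$ and $\|\lambda_n\|_\infty$ bounded and with energy tending to zero. By (2.1), a subsequence converges locally in $W^{2,2}$, hence locally uniformly, to a conformal minimal immersion. The frames $e^{-\lambda_n}\partial_iF_n$ converge in $W^{1,2}$, and $\Delta\lambda_n$ is a sum of Jacobians of their components. By Wente's inequality [20], $\lambda_n$ converges locally uniformly. Thus lengths and integrals of $|A|^2$ converge. Transition maps between charts are conformal, so they subconverge smoothly, and charts can be patched as in the Cheeger–Gromov construction.

The next lemma fixes $\varepsilon_0$. It is an intrinsic form of the isothermal radius estimate of Sun and Zhou [18], who adapt Anderson's harmonic radius argument.

**Lemma 2.1.** *There are $\varepsilon_0,c_0>0$ such that every $y\in\Sigma$ has charts of all radii less than $c_0\rho(y)$.*

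*Proof.* Let $i(y)$ be the supremum of the radii of charts at $y$. If the lemma fails, point-picking and rescaling give $y_n\in\Sigma_n$ with $i(y_n)=1$, $i\ge1/2$ on $\mathcal B_n(y_n)$, and $\int_{\mathcal B_n(y_n)}|A|^2\to0$. The charts patch to a complete totally geodesic limit, which is a plane. The conformal structures converge smoothly, so uniformizing gives conformal embeddings $D_{10}\to\Sigma_n$, centered at $y_n$, that converge to an isometry. Their conformal factors tend to 1 uniformly on $D_5$. Hence $i(y_n)\ge5$, a contradiction. ∎

**2. Laminations and sheets.** We say that $\Sigma_n$ is *proper in $O$* if each compact subset of the open set $O$ meets $\Sigma_n$, for $n$ large, in a compact set disjoint from $\partial\Sigma_n$.

**Proposition 2.2.** *Let $\Sigma_n$ be proper in $O$. Suppose that, on each compact subset of $O$, the energy tends to zero and $\rho$ is uniformly bounded below. Then a subsequence converges, as closed sets, to a minimal lamination $\mathcal L$ of $O$.*

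*Moreover, let $f$ be a local diffeomorphism from a simply connected surface $\Omega$ into a leaf, and let $y_n\in\Sigma_n$ converge to $f(\zeta_0)$. Then there are local diffeomorphisms $f_n$ into $\Sigma_n$, defined on domains exhausting $\Omega$, with $f_n(\zeta_0)=y_n$ and $f_n\to f$ locally in $W^{2,2}$. The induced metrics converge locally uniformly, and the conformal structures smoothly.*

*Proof.* Through each point of the limit set passes a limit of charts. It is a minimal disk with locally uniform size and curvature bounds. If two such disks meet and do not agree near the common point, they cross transversally somewhere. The crossing persists under uniform approximation, so the approximating charts intersect. As $\Sigma_n$ is embedded, they overlap in an intrinsic ball of definite size. Their limits then agree there, contradicting transversality. Hence the disks form a lamination. Patching charts gives the maps $f_n$. ∎

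We call $f_n$ a *lift* of $f$, and we lift curves in the same way.

Consider a thin cylinder over a small disk in a leaf. Two lifts of nearby disks that meet in the cylinder agree there up to reparametrization, and we identify them. The resulting classes are the *sheets*. For each $n$ there are finitely many, since the area is finite. A sheet need not be a graph, but it projects with degree one, so it separates the top of the cylinder from the bottom. The sheets are therefore linearly ordered.

Continuation along a path in a two-sided leaf preserves this order and depends only on the homotopy class of the path. Continuation around a loop is its *monodromy*. A sheet is fixed by the monodromy exactly when the lift closes up.

Let $f_n,g_n$ be lifts of the same map into a horizontal plane, with $f_n$ below or equal to $g_n$. Let $\nu_n\to e_3$, and let $V'\Subset V\Subset\Omega$ be open. For $n$ large,
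$$\inf_{V'}\langle g_n,\nu_n\rangle\ge\inf_V\langle f_n,\nu_n\rangle,\qquad \sup_{V'}\langle f_n,\nu_n\rangle\le\sup_V\langle g_n,\nu_n\rangle.\tag{2.2}$$
Indeed, a ray in the direction $-\nu_n$ from the upper sheet meets the lower one, and symmetrically.

When $\rho$ is not bounded below, we pass to a subsequence along which the graphs of $\rho$ converge as closed subsets of $O\times[0,\infty]$. Then the singular set $\mathcal S$ is closed, each of its points is a limit along the whole subsequence, and $\rho$ is locally bounded below off $\mathcal S$. Assertions made for all points or sheets in a compact region, for $n$ large, are always obtained by passing to a convergent subsequence of supposed exceptions.

## 3. Weak convex hull properties

The first lemma is the classical support plane argument.

**Lemma 3.1.** *Let $D$ be a compact surface with $\partial D\subset\overline B_r$ and $D\not\subset B_{2r}$. Then $\int_{D\setminus \overline B_r}H^2\ge\pi$.*

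*Proof.* Take $p\in D$ with $|p|\ge2r$. Let $v$ be a unit vector making an angle less than $\pi/3$ with $p$. The maximum of $\langle\cdot,v\rangle$ on $D$ is attained outside $\overline B_r$, at a point with normal $\pm v$ and $K\ge0$. These vectors fill a cap of area $\pi$. Now use the area formula and $H^2\ge K$. ∎

**Lemma 3.2.** *There is $c_1\in(0,\pi]$ with the following property. Let $D$ be a compact connected surface whose boundary lies in, and meets both of, the balls of radius $|p-q|/20$ about two points $p\ne q$. Then $\int_DH^2\ge c_1$.*

*Proof.* Assume that $p,q=\pm e_3$. By Lemma 3.1 we may assume that $D\subset B_4$. The function $f=x_1^2+x_2^2-\frac12x_3^2+\frac14$ is negative on $\partial D$ and satisfies $\Delta_Df\ge1-16|H|$. Since $\int f_+^2\Delta_Df\le0$, Cauchy–Schwarz gives $\int f_+^2\le C\int H^2$.

There is $y\in D$ with $y_3=0$, and $f\ge1/8$ on $B_{1/4}(y)$. The monotonicity formula [17] gives
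$$\pi\le C\Big(|D\cap B_{1/4}(y)|+\int H^2\Big)\le C\int H^2.\qquad∎$$

We call $\Sigma$ *acyclic* in an open set $U$ if it is properly embedded without boundary in $U$ and, for every ball $B$ with $2B\subset U$, every closed curve in $\Sigma\cap B$ bounds in $\Sigma\cap2B$. By Lemma 3.1, a compact disk with energy less than $\pi$ and boundary outside $U$ is acyclic in $U$.

## 4. Structure theorem

**1. Statement.** The absolute constant $\delta_0>0$ will be taken small enough for the arguments below.

**Definition 4.1.** Let $x\in\Sigma$. The surface is *$\delta$-helical in $B_r(x)$* if there is a line through $x$, the *axis*, with unit direction $v$ and distance function $d$, such that:

(a) $\Sigma\cap B_r(x)$ is $\delta r$-dense in $B_r(x)$, and $|\rho-d|\le\delta r$ on it;

(b) if $y\in\Sigma\cap B_r(x)$ and $d(y)\ge10\delta r$, then $|\langle z-y,v\rangle|\le\delta\,d(y)$ for all $z\in\mathcal B_{d(y)/2}(y)$;

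(c) no closed curve of length at most $4r$ in $\Sigma\cap B_r(x)\cap\{d\ge r/3\}$ links the axis.

**Theorem 4.2.** *Given $\delta\in(0,\delta_0]$, there are $\varepsilon>0$ and $R>1$ such that the following holds. If $x\in\Sigma$, $\Sigma$ is acyclic in $B_{Rr}(x)$, and*
$$\int_{\Sigma\cap B_{Rr}(x)}H^2\le\varepsilon,\qquad\rho(x)\le\delta^3r,$$
*then $\Sigma$ is $\delta$-helical in $B_r(x)$.*

**Corollary 4.3.** *There is $\varepsilon>0$ such that the following holds. If $\Sigma\subset\{x_3>0\}$ is a compact embedded disk with $\partial\Sigma\cap B_r=\emptyset$ and $\int H^2\le\varepsilon$, then $\rho\ge\varepsilon r$ on $\Sigma\cap B_{\varepsilon r}$.*

*Proof.* Otherwise, for $\varepsilon$ small, $\Sigma$ is $\delta_0$-helical in a ball of radius $r/2R$ centered in $B_{\varepsilon r}$. This contradicts the density in (a). ∎

To prove Theorem 4.2 we study sequences for which its conclusion is already known on small scales. One exceptional point is allowed, for use in Section 5.

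**Definition 4.4.** Let $Z=\emptyset$ or $Z=\{0\}$. A sequence $\Sigma_n$, proper in $\mathbb R^3\setminus Z$, is *admissible* if it satisfies the following.

(E) The energy tends to zero on compact subsets of $\mathbb R^3\setminus Z$.

(T) If $Z=\emptyset$, then $\Sigma_n$ is acyclic in $B_{R_n}$, with $R_n\to\infty$. If $Z=\{0\}$, then for all $R,\tau>0$ and $n$ large, every closed curve in $\Sigma_n\cap B_R$ is homologous in $\Sigma_n\cap B_{2R}$ to a cycle in $B_\tau$.

(H) For each compact $K\subset\mathbb R^3\setminus Z$ there is $r_K>0$ such that, for $n$ large, $\Sigma_n$ is $\delta_0$-helical in $B_r(y)$ whenever $y\in\Sigma_n\cap K$, $r\le r_K$ and $\rho(y)\le\delta_0^3r$.

We use (T) through the following consequence.

(T′) Let $\sigma_n\subset\Sigma_n\cap B_R$ be closed curves. Let $\alpha_n\subset\Sigma_n$ be closed curves, or arcs with endpoints outside $B_{2R}$, that stay a fixed distance from $Z$. Then $\sigma_n\cdot\alpha_n=0$ for $n$ large.

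If $Z=\emptyset$, $y_n$ is bounded and $0<r_n\le1$, then $(\Sigma_n-y_n)/r_n$ is again admissible.

**2. Limits of admissible sequences.** In the next statement the points of $\mathcal S\cup Z$ are understood to be removed from the leaves.

**Proposition 4.5.** *An admissible sequence subconverges, off $\mathcal S\cup Z$, to a lamination $\mathcal L$ of one of three types.*

1. *$\mathcal S=\emptyset$ and the leaves are parallel planes.*
2. *$\mathcal S=\emptyset$ and the only leaf is a helicoid.*
3. *$\mathcal S\ne\emptyset$. After a rotation, the leaves are horizontal planes and $\mathcal S$ is locally a Lipschitz graph over the vertical axis. A horizontal plane that misses $Z$ contains at most one point of $\mathcal S$, and the monodromy of a simple loop about that point fixes no sheet. If $Z=\emptyset$, then $\mathcal S$ is an entire graph and the planes fill $\mathbb R^3$.*

*Let $\rho_\infty(y)$ be the function $\rho$ of the helicoid in type (2). In the other types let it be the distance from $y$ to $\mathcal S$ within the plane through $y$, possibly infinite. If $y_n\in\Sigma_n$ converge to $y\notin Z$, then*
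$$\min\{\rho_\infty(y),\operatorname{dist}(y,Z)\}\le\liminf\rho(y_n)\le\limsup\rho(y_n)\le\rho_\infty(y).\tag{4.1}$$

*Proof.* Write $\delta=\delta_0$, and let $\mathcal L$ be given by Proposition 2.2. At a point of $\mathcal L$, $\rho$ stands for any limit of its values at approximating points.

*Step 1: a smooth disk through each singular point.* Let $p\in\mathcal S$, which we move to the origin for this step. Take $y_n\to p$ with $\rho(y_n)\to0$. For each small dyadic $r$, $\Sigma_n$ is $\delta$-helical in $B_r(y_n)$ for $n$ large. We may assume that the axes converge to a line $\ell_r$, with distance function $d_r$.

By (a), points of $B_r$ with $d_r>10\delta r$ are not singular. By (b), Lemma 2.1 and interior estimates for harmonic functions, a leaf through such a point has $|A|\le C/d_r$ there, and its normal is within $C\delta$ of $\ell_r$. In particular, $\ell_r$ and $\ell_{r/2}$ make an angle at most $C\delta$.

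Choose rotations $Q(t)$, with $t|Q'(t)|\le C\delta$, that take $\ell_r$ to within $C\delta$ of the vertical when $r/4\le t\le r$. Use $(\zeta,h)=Q(|z|)z\in\mathbb C\times\mathbb R$ as coordinates. There is $r_1>0$, locally uniform in $p$, such that the following hold in $B_{4r_1}$:

- $\rho\le|\zeta|+C\delta|z|$;
- where $|\zeta|>C\delta|z|$ there are no singular points, and the leaves are local graphs $h=u(\zeta)$ with $|\nabla u|\le C\delta$.

Let $\mathcal C=\{|h|\le|\zeta|,\ 0<|\zeta|<r_1\}$. From $y\in\mathcal L\cap\mathcal C$, follow the leaf radially inward. Let $m(y)$ be the value of $|\zeta|$ at which this curve leaves $\mathcal C$, with $m(y)=0$ if it never does. The function $m$ is constant on radial curves. These cross $\{|h|=|\zeta|\}$ transversally, and $|\partial_\theta u|\le C\delta|\zeta|$, where $\theta=\arg\zeta$. Hence, for a path in $\mathcal C$ from $y'$ to $y$ within a leaf,
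$$m(y)\le m(y')\exp\Big(C\delta\int|d\theta|\Big).\tag{4.2}$$

So $D=\{m=0\}$ is a relatively closed union of leaves of $\mathcal L\cap\mathcal C$. It lies in $\{|h|\le C\delta|\zeta|\}$. By the density in (a), there are points of $\mathcal L$ tending to $0$ with $|h|$ close to $|\zeta|/2$. Their outward radial curves are disjoint from $D$ and subconverge to a radial curve in $D$. Thus $D$ is nonempty and meets a limit leaf.

By Theorem 1.2, $D\cup\{0\}$ is a lamination near $0$. Every point of $D$ is joined to $0$ by a radial curve of finite length, which must end in the local leaf through $0$. Therefore $D_p=D\cup\{p\}$ is a smooth minimal disk, a graph over $\{|\zeta|<r_1\}$, and $D_p\setminus\{p\}$ lies in a limit leaf.

We also need the following fact. Let $\gamma:(0,T]\to\mathcal L$, $T\le r_1/2$, be a unit speed path in a leaf with $\gamma(t)\to p$ as $t\to0$. Suppose that $\rho(\gamma(t))\ge c_2t$, where $c_2$ is absolute. Then $\gamma\subset D_p$ if $\delta$ is small. Indeed, $|\zeta|\ge c_2t/2$ along $\gamma$, so $|h|\le C\delta t$ and $\gamma\subset\mathcal C$. By (4.2),
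$$m(\gamma(T))\le t\,(T/t)^{C\delta/c_2}\longrightarrow0\quad\text{as }t\to0.$$

*Step 2: stable leaves are planes.* Let $L$ be a stable leaf. Add to it every $q\in\mathcal S$ with $D_q\setminus\{q\}\subset L$. This gives a smooth minimal surface $\hat L$, which is still stable because the added points are isolated.

Let $y\in L$ lie in a fixed compact subset of $\mathbb R^3\setminus Z$, at a small intrinsic distance $T$ from the metric boundary of $L$. A geodesic $\gamma$ of length $T$ joins $y$ to that boundary and converges to some $q\in\mathcal S$. Parametrize it from $q$. Then $\gamma(t)$ is at distance $t$ from the boundary, so Theorem 1.1(2) and lifting give $\rho(\gamma(t))\ge c_2t$. By Step 1, $y\in D_q\subset\hat L$.

The disks $D_q$ have locally uniform size, so $\hat L$ is complete outside $Z$. By Theorem 1.1(3), it is a plane, possibly punctured at $Z$.

Thus all limit leaves and all flat leaves are planes, minus sets that are discrete away from $Z$. These planes are parallel, since leaves are disjoint. Their union $\mathcal P$ is closed, and it contains $\mathcal S$ by Step 1.

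*Step 3: a non-flat leaf is a helicoid.* A non-flat leaf $L$ lies in a component $O$ of $\mathbb R^3\setminus\mathcal P$. As $O$ contains no limit leaves, $L$ is properly embedded in the simply connected set $O\setminus Z$, and so it is two-sided.

Each compact domain in $L$ has a neighborhood that meets no other local leaves. Monodromy permutes the finitely many sheets there and preserves their order, so it is trivial. Hence compact domains in $L$ lift to embedded domains in $\Sigma_n$. By (T′), $L$ has genus zero.

Apply Theorem 1.3 to $\mathcal L\cap\overline O$, with $X=(\mathcal S\cap\partial O)\cup Z$. It shows that $\mathcal P=\emptyset$, that $L$ is the only leaf, and that $\overline L$ is properly embedded. If $\overline L$ were not simply connected, it would contain a closed curve and a proper arc that cross once and avoid $Z$. This contradicts (T′). So $\overline L$ is a helicoid by Theorem 1.4. Lifting gives (4.1).

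*Step 4: the singular set.* From now on all leaves are horizontal planes. The lower bound in (4.1) follows by lifting flat disks. For the upper bound, lift a path that ends close to a singular point. There $\rho$ is small by (a), and $\rho$ is 1-Lipschitz.

Let $p\in\mathcal S$ and let $r$ be small. By (b), the axis of $B_r(y_n)$ is within $C\delta$ of the vertical. By (a), $\mathcal S\cap B_r(p)$ lies within $C\delta r$ of the vertical line through $p$. So $\mathcal S$ is locally a $C\delta$-Lipschitz graph over a closed set of heights. By (a) and (4.1), there are points of $\mathcal S$ within $C\delta r$ of $p\pm\frac r2e_3$. Hence this set of heights has no gaps. Each component of $\mathcal S$ therefore continues upward and downward unless it reaches $Z$.

*Step 5: the sheets spiral.* Consider a simple loop in a leaf that encloses exactly one singular point $p$ and no point of $Z$. Suppose that it has closed lifts. Lifting a homotopy gives closed lifts of the horizontal circle of small radius $r/2$ about $p$. They have length $\pi r+o(1)$ and link the axis of $B_r(y_n)$. This contradicts (c).

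*Step 6: there is one singular point at each height.* Suppose that a horizontal plane $P$ misses $Z$ and contains two points of $\mathcal S$. Choose in $P\setminus\mathcal S$:

- a line $\alpha$ separating the two points;
- a short segment $\beta$ crossing $\alpha$ once;
- simple loops $\sigma_1,\sigma_2$ on opposite sides of $\alpha$, based at the endpoints of $\beta$, each enclosing exactly one singular point.

Let $B_R$ contain $\beta,\sigma_1,\sigma_2$ in its interior, and replace $\alpha$ by $\alpha\cap B_{3R}$. Vertical translates of these curves by at most $2\tau$ have the same properties if $\tau$ is small.

Let $I_n$ be the finite ordered set of sheets over $\beta$ lying between two chosen sheets at heights $\pm\tau+o(1)$ from $P$. By Step 5, the monodromies of $\sigma_i$ and $\sigma_i^{-1}$ move each sheet in opposite directions. They change heights by $o(1)$, so at least one of the two images lies in $I_n$. Thus the equivalence relation that $\sigma_i$ generates within $I_n$ has classes with at least two elements.

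Form the bipartite graph whose vertices are the classes of the two relations and whose edges are the elements of $I_n$. It is finite and every vertex has degree at least two, so it contains a cycle. The cycle gives a closed curve in $\Sigma_n\cap B_R$, made of lifts of $\sigma_i^{\pm1}$ and of lifts of $\beta$ in distinct sheets. This curve has odd intersection number with the lift of $\alpha$ in one of those sheets, contradicting (T′). ∎

**Lemma 4.6.** *Let $\Sigma_n$ be admissible with $Z=\emptyset$. Suppose that the limit is of type (2), or of type (3) with $\mathcal S$ a vertical line. If $0\in\Sigma_n$ and $\rho(0)\le\delta^3$, where $\delta\le\delta_0$, then $\Sigma_n$ is $\delta$-helical in $B_1$ for $n$ large.*

*Proof.* Regard a limit of type (3) as having pitch $a=0$ and axis $\mathcal S$. By (1.1) and (4.1), the pitch and the distance from the origin to the axis are at most $C\delta^3$. Take the parallel line through the origin. Then (a) follows from (1.1) and (4.1). Property (b) holds because the height varies by at most $Ca+o(1)$ on the balls in question.

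Curves violating (c) would converge to a closed curve in a leaf that winds about the axis, exactly once because of the length bound. A helicoid contains no such curve. In type (3), its monodromy would fix a sheet. ∎

**3. The planes do not tilt.** The next lemma is an excess decay argument in the tradition of De Giorgi and Allard. Since the sheets do not close up, the linearization takes place on the universal cover of the punctured plane, and embeddedness controls the multivaluedness.

**Lemma 4.7.** *Let $\Sigma_n$ be admissible with $Z=\emptyset$ and $0\in\Sigma_n$. Let $a_n\le1$ satisfy $\rho(0)/a_n\to0$, and suppose that*
$$\int_{\Sigma_n\cap B_r}H^2\le r\qquad\text{for }a_n\le r\le1.$$
*If $\Sigma_n$ and $\Sigma_n/a_n$ both converge, then the planes of the two limits are parallel.*

*Proof.* We may round $a_n$ up to a power of 2, and we consider only dyadic $r\in[a_n,1]$. For any such $r_n$, the surfaces $\Sigma_n/r_n$ subconverge to a limit of type (3) with $0\in\mathcal S$. The leaf through the origin is a plane punctured only there. We identify it with $\mathbb C\setminus\{0\}$, taken horizontal, and let $\Omega$ be its universal cover.

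For $y\in\Sigma_n\cap\partial B_r$, let $G(y)$ be the set of points joined to $y$ by a path of length less than $12r$ in $\Sigma_n\cap\{r/2<|z|<2r\}$. Put
$$e_n(r)=\min_{y,\ |\nu|=1}\ \sup_{z\in G(y)}\frac{|\langle z,\nu\rangle|}{r}.$$
The minimum is attained, by lower semicontinuity, at some $y_n(r)$ and $\nu_n(r)$. By the first paragraph, $\max_re_n(r)\to0$, and $\nu_n(r_n)$ tends to the normal of the corresponding limit.

Rescale $r_n$ to 1 and let $k$ be a fixed integer. Let $f_n^k$ be the lift of the covering map $\Omega\to\mathbb C\setminus\{0\}$ through $y_n(2^k)$, with base point of argument in $[-\pi,\pi]$. For $n$ large, $f_n^k$ maps any given compact subset of
$$V_k=\{2^{k-1}<|\zeta|<2^{k+1},\ |\arg\zeta|<2\pi\}$$
into $G(y_n(2^k))$.

*Claim 1. For $n$ large and suitable choices of sign, $|\nu_n(r)-\nu_n(2r)|\le C(e_n(r)+e_n(2r))$.*

Rescale $r$ to 1, and suppose for instance that $f_n^0$ is not above $f_n^1$. By (2.2), along a full turn of $|\zeta|=3/2$ we have
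$$\langle f_n^1,\nu_n(1)-\nu_n(2)\rangle\ge-e_n(1)-2e_n(2).$$
If the difference of the two unit vectors is nonzero, its direction is asymptotically horizontal. Evaluating at the opposite point of the circle proves the claim.

*Claim 2. Let $\omega_n(r)=r^{1/4}+(a_n/r)^{1/4}$. Then $\max_r e_n(r)/\omega_n(r)\to0$.*

Suppose that along a subsequence the maximum is at least $\theta>0$, and let it be attained at $r_n$. Put $\epsilon_n=e_n(r_n)$. Since $\epsilon_n\to0$, we have $r_n\to0$ and $r_n/a_n\to\infty$. Rescale $r_n$ to 1. For fixed $k$ and $R\ge1$, and $n$ large,
$$e_n(2^k)\le2^{|k|/4}\epsilon_n,\qquad\int_{\Sigma_n\cap B_R}H^2\le Rr_n=o(\epsilon_n^2).\tag{4.3}$$
The last equality holds because $\epsilon_n\ge\theta r_n^{1/4}$.

Let $\nu_n=\nu_n(1)$ and $u_n^k=\langle f_n^k,\nu_n\rangle/\epsilon_n$. By Claim 1, $|\nu_n(2^k)-\nu_n|\le C_k\epsilon_n$, so $u_n^k$ is locally bounded on $V_k$.

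We show that it is locally bounded on $\Omega$. By (2.1) and (4.3), in a chart its Laplacian tends to zero in $L^2$, so it differs from a harmonic function by $o(1)$ uniformly. Over any small disk in $\mathbb C\setminus\{0\}$, some branch of some $f_n^j$ has bounded normalized height. Every other sheet is above, below or equal to this one. So by (2.2), $u_n^k$ is bounded on one side near each point of $\Omega$. Harnack's inequality then propagates the two-sided bound from $V_k$ along chains of disks.

Thus, along a subsequence, each $u_n^k$ converges locally uniformly to a harmonic function $u^k$ on $\Omega$. By (2.2), the $u^k$ and all their deck translates are ordered. Since $\Omega$ is conformally $\mathbb C$, Liouville's theorem shows that they differ by constants. Hence $u^0=w+b\arg\zeta$, with $w$ single-valued and harmonic.

By (4.3) there are linear functions $l_k$ with
$$|u^k-l_k|\le2^{k+|k|/4}\quad\text{on }V_k.\tag{4.4}$$
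Letting $k\to-\infty$ shows that $b=0$, and that the Fourier expansion of $w$ has no logarithmic term and no negative powers. Letting $k\to+\infty$ removes the powers of degree at least two. So $u^k=l+\beta_k$, with $l$ linear and $\beta_k$ constant. Averaging (4.4) over a circle gives $|\beta_{-4}|\le1/8$.

Let $\nu_n'$ be the normalization of $\nu_n-\epsilon_n\nabla l$. Then $\langle f_n^{-4},\nu_n'\rangle/\epsilon_n\to\beta_{-4}$ locally uniformly on $\Omega$. Take $y\in\partial B_1$ on this lift, with bounded argument. The set $G(y)$ lies in the image of a fixed compact subset of $\Omega$. Therefore $e_n(1)\le\epsilon_n/4$ for $n$ large. This contradiction proves Claim 2.

The sum of $\omega_n(r)$ over dyadic $r\in[a_n,1]$ is bounded. The two claims therefore give $|\nu_n(1)-\nu_n(a_n)|\to0$. ∎

**4. The singular curve is a line.**

**Proposition 4.8.** *If $Z=\emptyset$ and the limit is of type (3), then $\mathcal S$ is a vertical line. Each of its points is a limit of points about which suitable dilations of $\Sigma_n$ subconverge to a helicoid.*

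*Proof.* Fix $p\in\mathcal S$. Call $y\in\Sigma_n\cap B_3(p)$ a *core point* if $\rho\ge\rho(y)/2$ on $\Sigma_n\cap B_{10\rho(y)}(y)$. By repeated halving, every $z\in\Sigma_n\cap B_2(p)$ with $\rho(z)$ small is within $20\rho(z)$ of a core point. By (4.1), $\rho\to0$ uniformly on core points.

If $y_n$ are core points, then $(\Sigma_n-y_n)/\rho(y_n)$ subconverges to a helicoid. Indeed, (4.1) excludes type (1). In type (3) it would give a singular point at distance 1 from the origin, which the definition of a core point excludes. This proves the second assertion.

By Lemma 4.6 and a diagonal argument, we can choose $\eta_n\to0$ so slowly that $\Sigma_n$ is $\eta_n$-helical in $B_{\eta_n^{-3}\rho(y)}(y)$ for every core point $y$, and that these radii tend to zero uniformly.

Let $\mu_n$ be the measure $H^2\,dA$ on $\Sigma_n$. For a core point $y$ define
$$s(y)=\sup\big(\{0\}\cup\{s\le1:\mu_n(B_s(y))>s\}\big),\qquad r(y)=\max\{\eta_n^{-3}\rho(y),\,s(y)\}.$$
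By (E), $r(y)\to0$ uniformly. Call $y$ *quiet* if $r(y)=\eta_n^{-3}\rho(y)$. If $y$ is not quiet, then $\mu_n(B_{r(y)}(y))\ge r(y)$.

The surface is $\eta_n$-helical in $B_{r(y)}(y)$ if $y$ is quiet, and $\delta_0$-helical there in any case, by (H). Lemma 4.7 applies to any sequence of core points $y_n$, with $a_n=r(y_n)$. It shows that on this scale the limit planes are still horizontal. By (b), the axis makes an angle $o(1)$ with the vertical at quiet points, and at most $C\delta_0$ at all core points.

By (a), there is a point of $\Sigma_n$ with small $\rho$ near the upper half of the axis, at distance about $r(y)/2$ from $y$. So there is a core point $y'$ with
$$\Big|y'-y-\tfrac12r(y)e_3\Big|\le\begin{cases}o(1)\,r(y)&\text{if $y$ is quiet},\\ C\delta_0\,r(y)&\text{otherwise},\end{cases}\tag{4.5}$$
provided $y$ stays in, say, $B_{3/2}(p)$.

Fix $T\in(0,1]$. Start from a core point near $p$ and iterate $y\mapsto y'$ until the height has increased by $T$. Each step rises by between $r(y)/4$ and $3r(y)/4$, and its horizontal displacement is less than its rise. The process stops, because $\rho$ has a positive lower bound on $\Sigma_n\cap\overline B_3(p)$.

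The quiet steps have total horizontal displacement $o(1)$. The other steps traverse disjoint intervals of heights, each contained in the projection of the corresponding ball $B_{r(y)}(y)$. By Vitali's lemma, the union of these balls is covered by the triples of a disjoint subfamily. The radii of that subfamily sum to at most $\mu_n(B_4(p))$, which tends to zero. So these steps also have total horizontal displacement $o(1)$.

The final points therefore converge to $p+Te_3$, and this point belongs to $\mathcal S$. Since $\mathcal S$ is an entire graph, it is a vertical line. ∎

**5. The induction on scale.**

*Proof of Theorem 4.2.* First let $\delta=\delta_0$. Suppose that for each $n$ there is a counterexample $(\Sigma_n,x_n,r_n)$ with $\varepsilon=1/n$ and $R=10n$. Call a pair $(y,s)$ *bad* if $y\in\Sigma_n$, $\rho(y)\le\delta_0^3s$, and $\Sigma_n$ is not $\delta_0$-helical in $B_s(y)$.

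Start from $(x_n,r_n)$. Whenever possible, replace $(y,s)$ by a bad pair $(y',s')$ with $|y'-y|\le ns$ and $s'\le s/2$. The centers stay in $\overline B_{2nr_n}(x_n)$, where $\rho$ has a positive lower bound, so the process stops. Translate and rescale the last pair to $(0,1)$.

The resulting sequence is admissible with $Z=\emptyset$ and $r_K=1/2$. By (4.1), its limit is not of type (1). By Proposition 4.8 and Lemma 4.6, $\Sigma_n$ is $\delta_0$-helical in $B_1$ for $n$ large. This is a contradiction.

It follows that, when $Z=\emptyset$, conditions (E) and (T) imply (H). For any $\delta\le\delta_0$, a sequence of counterexamples rescaled to $B_1$ is therefore admissible, and the same argument gives a contradiction. ∎

*Proof of Theorem 0.2.* The disks satisfy (E) and, by Lemma 3.1, (T). So they are admissible, and Propositions 4.5 and 4.8 apply. ∎

## 5. Bounded energy and ends

*Proof of Theorem 0.1.* Part (1) follows from the choice of subsequence in Section 2. We may also assume that $H^2\,dA$ converges weakly in $U$ to a measure $\mu$ of mass at most $W$.

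Call $z\in U$ a *neck point* of a sequence if there are balls $B^n$ shrinking to $z$ and closed curves in $\Sigma_n\cap B^n$ that do not bound in $\Sigma_n\cap2B^n$. The curves may be taken simple.

Suppose that a sequence has $k\ge2$ neck points. For $n$ large, cut $\Sigma_n$ along the $k$ disjoint curves. The dual graph is connected, with $k$ edges and at most $b_1$ independent cycles, so it has at least $k+1-b_1$ vertices. At most $2k/3$ of them have degree three or more, and at most $b_1+1$ pieces meet $\partial\Sigma_n$. So at least $k/3-2b_1$ pieces have boundary consisting of one or two of the curves. Each such piece has energy at least $c_1$, by Lemma 3.1 or 3.2. Hence $k\le CW$.

After passing to subsequences finitely many times, we may therefore assume that no subsequence has additional neck points. Every other point of $U$ then has a neighborhood in which $\Sigma_n$ is acyclic for $n$ large. Theorem 4.2 applies on all small scales at each $p\in\mathcal S$ that is not a neck point and satisfies $\mu(\{p\})<\varepsilon(\delta)$. This proves (2).

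For $\mathcal H^1$-almost every $p$ there is $M$ such that $\mu(B_s(p))\le Ms$ for small $s$ [8, Theorem 6.9]. Let $p\in\mathcal S$ be such a point, and not a neck point. Take $y_n\to p$ with $\rho(y_n)\to0$. Let $q_j,q_j'\in\mathcal S\setminus\{p\}$ tend to $p$, with
$$a_j=|q_j'-p|\le r_j=|q_j-p|.$$
Choose $n=n_j$ so large that the following hold:

- the points $p,q_j,q'_j$ are within $a_j/j$ of points of $\Sigma_n$ at which $\rho\le a_j/j$, the first of these being $y_n$;
- the energy in $B_s(y_n)$ is at most $5Ms$ for all $s$ between $a_j$ and a fixed small radius.

Then $(\Sigma_{n_j}-y_{n_j})/r_j$ is admissible and satisfies the hypotheses of Lemma 4.7, with inner radius $a_j/r_j$. By that lemma and Proposition 4.8, its limits on the two scales have the same singular line. So $(q_j-p)/r_j$ and $(q_j'-p)/a_j$ subconverge to points of one line through the origin.

It follows that the tangent cone of $\mathcal S$ at $p$ is contained in a line. The set of points with this property is covered by countably many Lipschitz graphs [8, Lemma 15.13]. This proves (3). ∎

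*Proof of Theorem 0.3.* Choose a compact domain $\Sigma_0\supset\partial\Sigma$ whose complement consists of annular ends of total energy less than $c_1$.

*Step 1: the blow-downs are admissible with $Z=\{0\}$.* Condition (E) is clear. Suppose that $\Sigma_0\subset B_R$. A closed curve in $\Sigma\cap B_R$ is homologous to a cycle in $\Sigma_0$. The homology is a compact domain with boundary in $B_R$, so it lies in $B_{2R}$ by Lemma 3.1. This gives (T).

For $|y|$ large, a simple closed curve in $\Sigma\cap B_{|y|/20}(y)$ lies in an end. It cannot be essential there, for Lemma 3.2 would apply to the annulus between it and $\Sigma_0$. So it bounds a disk in the end, and Lemma 3.1 shows that $\Sigma$ is acyclic in $B_{|y|/20}(y)$. Theorem 4.2 now gives (H), and in fact gives it with any $\delta$ in place of $\delta_0$.

*Step 2: the possible limits.* Consider a limit of type (3). Since $\delta$ is arbitrary, Step 4 of the proof of Proposition 4.5 shows that $\mathcal S$ is vertical. So $\mathcal S$ is a line missing the origin, or it consists of one or both vertical rays from the origin.

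Now let the limit have horizontal leaves, with $\mathcal S$ contained in the vertical axis. Consider the sheets over the unit circle at heights in $[-2,2]$. If one of them is not fixed by the monodromy, its orbit is monotone, has steps of size $o(1)$, and contains no fixed sheet. As there are finitely many sheets, the orbit passes within $o(1)$ of every height in $[-1,1]$. On the other hand, sheets are fixed near any nonzero height with no singular point, because the flat disk lifts.

Hence the monodromy is trivial in type (1), and a single ray cannot occur in type (3). Thus every limit not of type (1) has a full line as its axis. Let $a\ge0$ be its pitch and $b$ the distance from the origin to the axis.

*Step 3: comparing scales.* Call $R$ *curved* if there is $y\in\Sigma$ with $R\le|y|\le2R$ and $\rho(y)\le R/2$. Let $\Sigma/R_n$ converge. By (1.1) and (4.1), we have the following.

- If the $R_n$ are curved, then the limit is not of type (1), and $a+b\le C$.
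- If the limit is not of type (1) and $t>C'(a+b)$, then $tR_n$ is curved for $n$ large, locally uniformly in $t$.

So there is $T>1$ such that, whenever $R$ is large and curved, every scale in $[TR,T^2R]$ is curved. By iteration, either all large scales are curved or none is.

Suppose that all are. Applying the first observation to $tR_n$ gives $a+b\le Ct$ for every $t>0$, so $a=b=0$. This is alternative (2). In this case there is a divergent sequence of intrinsic balls, each with $\int|A|^2=\varepsilon_0$, so alternative (1) fails.

*Step 4: finite total curvature.* Suppose that no large scale is curved. Then every blow-down is of type (1). Choose $R_n\to\infty$ with $\partial B_{R_n}$ transverse to $\Sigma$. Each end $E$ contains an essential simple closed curve $\sigma_n\subset\partial B_{R_n}$. After rescaling, a point of $\sigma_n$ subconverges to a point of a limit plane $P$.

If $0\notin P$, then $P\cap\overline B_2$ lifts to a disk in $E$ that contains $\sigma_n$, which is impossible. So $0\in P$. By Step 2, $P\cap\{1/2\le|z|\le2\}$ lifts to an embedded annulus in $E$. It contains $\sigma_n$, so it is essential.

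The lifts are bounded in $W^{2,2}$ and their metrics converge. By Fubini's theorem, some concentric circle has a lift of total curvature at most $C$. These curves, one in each end, bound compact domains that exhaust $\Sigma$ and have fixed Euler characteristic. The Gauss–Bonnet theorem bounds $\int K$ over these domains. Since $|A|^2=4H^2-2K$, we conclude that $\int_\Sigma|A|^2<\infty$. ∎

## 6. Examples illustrating the hypotheses

**1. The exponent cannot be lowered.** Fix a compactly supported graph with $\int|A|^2>\varepsilon_0$. A copy scaled by $s$ has $\int|H|^p=Cs^{2-p}$. Insert very small copies into a plane at the points of finer and finer nets of the unit disk. For $p<2$ this gives embedded disks in a half-space with $\|H\|_{L^p}\to0$ and a two-dimensional singular set. So Theorems 0.1 and 0.2 and Corollary 4.3 fail.

**2. The boundary condition must be extrinsic.** Let $X(t,\theta)=(\cosh t\cos\theta,\cosh t\sin\theta,t)$ for $|t|,|\theta|\le n$. For $\eta_n>0$ small, $X+\eta_n\theta N$ is an embedded disk, and its mean curvature is as small as we like in every norm. The intrinsic distance from its center to its boundary tends to infinity, yet the disks converge to a catenoid. Thus Theorem 0.2 has no intrinsic version, in contrast with the minimal case [5].

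**3. There may be several helicoidal ends.** Take the normal graphs of $\pm\eta\exp(-\sqrt{1+|x|^2})$ over a helicoid, with $\eta$ small, and join them by a small tube. The result is a properly embedded annulus. Its energy is finite, because $H$ decays exponentially and the area grows cubically. It has two ends and infinite total curvature. So Collin's theorem [6], that finite topology and two or more ends force finite total curvature, does not hold verbatim for finite Willmore energy. Theorem 0.3 takes its place.
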